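\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage{enumitem}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\title{Almost polynomial bounds for approximate rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\meas}{meas}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a finite $K$-approximate subring $X$ of an arbitrary associative ring is contained in $K^{O((\log\log K)^6)}$ additive cosets of a finite-by-nilpotent subring. The finite ideal exceeds $X$ in size by at most the same factor, and the nilpotent quotient has class $O(\log K(\log\log K)^6)$. In rings of bounded characteristic we obtain polynomial bounds, and the subring is finite. This answers a question of Krupi\'nski and Machado in bounded characteristic, and comes within a power of $\log\log K$ in the exponent of the bound they ask for in general. As an application we prove a sum--product theorem, valid in every ring, with a saving of $|X|^{c/(\log\log|X|)^6}$.
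\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $R$ be a ring, which in this paper is associative but need not be commutative or have an identity. The \emph{sum--product phenomenon} is the principle that a finite set $X\subseteq R$ can be almost closed under both addition and multiplication only for an algebraic reason. Quantitative forms of it are known in the integers \cite{es}, in prime fields \cite{bkt}, in $\Z/q\Z$ and quotients of $p$-adic rings \cite{bourgain.q,sg}, and in rings with few zero divisors \cite{tao}. Each of these results makes essential use of the ring in question.

A convenient way to pose the problem for all rings at once is in terms of \emph{approximate subrings}. Following Krupi\'nski \cite{kru}, we call $X\subseteq R$ a \emph{$K$-approximate subring} if $0\in X=-X$ and $(X+X)\cup XX$ can be covered by $K$ additive translates of $X$. Here $XX=\{xy:x,y\in X\}$. Finite subrings are examples, and so are suitable boxes in nilpotent rings. Krupi\'nski and Machado have recently shown that every finite example is built from these two kinds, in analogy with the theorem of Breuillard, Green and Tao on approximate groups \cite{bgt}. To state their result, set $X_0=X$ and $X_{n+1}=X_n+X_n+X_nX_n$.

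\begin{theorem}[Krupi\'nski--Machado {\cite[Theorem 1.2]{km}}]\label{thm:km}
Let $X$ be a finite $K$-approximate subring of a ring $R$. Then there exist a subring $S\subseteq R$ and an ideal $I\lhd S$ such that
\begin{enumerate}
\item $I\subseteq X_3$;
\item $S/I$ is nilpotent of class $O_K(1)$;
\item $X$ can be covered by $O_K(1)$ additive cosets of $S$.
\end{enumerate}
\end{theorem}

The proof goes through model-theoretic compactness and gives no bound on the number of cosets. Krupi\'nski and Machado ask for explicit bounds, and specifically whether polynomial ones are possible \cite[Problem 1.5]{km}. They single out the number of cosets as the real difficulty. Our main result bounds it by a quantity that is very nearly polynomial. We assume throughout that $K\ge16$.

\begin{theorem}\label{thm:main}
Let $X$ be a finite $K$-approximate subring of a ring $R$. Then there exist a number $M\le K^{O((\log\log K)^6)}$, a subring $S\subseteq R$ and a finite ideal $I\lhd S$ such that
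\begin{enumerate}
\item $|X+I|\le M|X|$;
\item $S/I$ is nilpotent of class at most $\log M$;
\item $X$ can be covered by $M$ additive cosets of $S$.
\end{enumerate}
\end{theorem}

The implied constant is absolute. In particular, if $R$ is a ring of matrices or a product of fields then the bounds do not depend on the size of the matrices or on the number of factors.

The argument bounding the nilpotency class comes from Tointon's effective theorem on approximate subgroups of residually nilpotent groups \cite{tointon}, which builds on work of Gleason \cite{gleason} and of Breuillard, Green and Tao \cite{nfdl}. The idea there is that a chain of subgroups must be short if each link forces an approximate group to grow, and that links forcing no growth can be absorbed into a finite normal subgroup. We apply this to a chain of annihilators in Lemma \ref{lem:chain}, and a similar count halts the construction in Lemma \ref{lem:decrement}. In \cite{tointon} the chain comes from a central series that is available by hypothesis. Here nothing is assumed about $R$, and most of our work goes into producing the chain without losing too much of $X$.

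\begin{remark*}
Theorem \ref{thm:main} falls short of a polynomial bound, and we leave open whether one holds in every ring. One factor of $\log\log K$ is inherited from Raghavan's bound in Freiman's theorem \cite{raghavan}, and the other five come from our argument. We also do not recover the containment $I\subseteq X_3$, or the bound $4\log_2K$ on the class that is obtained in \cite{km} at the cost of losing control of $I$.
\end{remark*}

\begin{remark*}
Only the factors of $\log\log K$ could be removed from Theorem \ref{thm:main}. The set $[-K,K]\cap\Z$ is an $O(K)$-approximate subring of $\Z$, whose only finite-by-nilpotent subring is $\{0\}$, so polynomially many cosets are needed. As for the class, the set of $\sum_{i=1}^sn_it^i\in\Z[t]/(t^{s+1})$ with $|n_i|\le N^i/(14i^2)$ is a $3^s$-approximate subring. If fewer than $N/14$ cosets of a subring $S$ cover it then $S$ contains a non-zero multiple of $t$, so $S/I$ has class at least $s$ for every finite $I$.
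\end{remark*}

\bigskip\noindent\textsc{Rings of bounded characteristic.}
Krupi\'nski \cite[\S5]{kru} showed, again by model theory, that in positive characteristic every approximate subring is commensurable with a genuine subring. For finite sets we prove this with polynomial bounds. The result is a ring-theoretic counterpart of Marton's conjecture, whose proof by Gowers, Green, Manners and Tao \cite{ggmt} is one of its ingredients.

\begin{theorem}\label{thm:char}
Let $R$ be a ring with $mR=\{0\}$ for some integer $m\ge2$, and let $X$ be a finite $K$-approximate subring of $R$. Then $X$ can be covered by $K^{O(m^3)}$ additive cosets of a finite subring $S$ satisfying $|X+S|\le K^{O(m^3)}|X|$.
\end{theorem}

The problem in \cite{km} is phrased in terms of four parameters, of which the first three should be polynomial in $K$ and the last logarithmic. In that language our results read as follows, and in bounded characteristic they give a complete positive answer.

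\begin{corollary}\label{cor:four}
Let $X$ be a finite $K$-approximate subring of $R$. Then there exist an $N_1$-approximate subring $Y\subseteq X+X$ such that each of $X,Y$ is covered by $N_2$ translates of the other, and an ideal $J\subseteq Y_{N_3}$ of the ring $\langle Y\rangle$ generated by $Y$ such that $\langle Y\rangle/J$ is nilpotent of class at most $N_4$, where
\[
N_1\le2K^7,\qquad N_2\le K^{O((\log\log K)^6)},\qquad N_3,N_4\le O(\log K(\log\log K)^6).
\]
If $mR=\{0\}$ then we may instead take $N_2\le K^{O(m^3)}$, $N_3\le O(m^3\log K)$ and $J=\langle Y\rangle$.
\end{corollary}

\bigskip\noindent\textsc{Sums and products in arbitrary rings.}
Our proofs use much less than the definition of an approximate subring. We call a finite non-empty set $X\subseteq R$ \emph{weakly $K$-closed} if $|X+X|\le K|X|$ and there is some $w\in R$ such that $xy\in w+X-X$ for at least $|X|^2/K$ pairs $(x,y)\in X\times X$. A finite $K$-approximate subring is weakly $K$-closed by the pigeonhole principle, and \emph{we shall prove Theorems \ref{thm:main} and \ref{thm:char} for all weakly $K$-closed sets}.

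Krupi\'nski and Machado deduce from their work a sum--product theorem for all rings in which the saving is an unspecified function tending to infinity \cite[Theorem 1.1]{km}. With $I$ controlled by its size, we can take the saving to be almost a power.

\begin{corollary}\label{cor:sp}
There is an absolute constant $c>0$ with the following property. Let $0<\varepsilon<1$, and let $X$ be a finite subset of a ring $R$, with $|X|$ large in terms of $\varepsilon$. Then either
\[
|X+X+XX|\ge|X|^{1+c\varepsilon/(\log\log|X|)^6},
\]
or $X$ is covered by $|X|^\varepsilon$ cosets of a subring $S$ having a finite ideal $I$ with $S/I$ nilpotent and $|X+I|\le|X|^{1+\varepsilon}$. If $R$ has no non-zero nilpotent elements then $S=I$. If $mR=\{0\}$ and $|X|$ is also large in terms of $m$, then the statement holds with $S=I$ and with the exponent $1+c\varepsilon/m^3$.
\end{corollary}

For sets of invertible elements the classical hypothesis is enough.

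\begin{corollary}\label{cor:units}
Let $A$ be a finite non-empty set of invertible elements in a ring with identity, and suppose that $|A+A|\le K|A|$ and $|AA|\le K|A|$. Then there is some $c\in A$ such that the conclusion of Theorem \ref{thm:main} holds for $c^{-1}A$, as does that of Theorem \ref{thm:char} if $mR=\{0\}$.
\end{corollary}

\bigskip\noindent\textsc{Outline of the paper.}
Section \ref{sec:background} contains the facts we need about progressions. In Section \ref{sec:prelim} we find a large progression whose products all lie in a single progression of comparable size, and we prove Theorem \ref{thm:char}. In Section \ref{sec:gauss} we study Gaussian measures on progressions. We use these in Section \ref{sec:norm} to construct a norm that is contracted by a large set of multipliers. In Section \ref{sec:general} we run the chain argument and prove Theorem \ref{thm:main} and Corollary \ref{cor:four}. Section \ref{sec:sp} contains the proofs of Corollaries \ref{cor:sp} and \ref{cor:units}.

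\section{Background on progressions}\label{sec:background}
For $U,V\subseteq R$ we write $nU$ for the $n$-fold sumset of $U$, and $\cov(U,V)$ for the least number of translates of $V$ needed to cover $U$. We use without comment the inequalities $\cov(U,W)\le\cov(U,V)\cov(V,W)$ and $\cov(U+U',V+V')\le\cov(U,V)\cov(U',V')$. If $0\in V=-V$, a set is \emph{$V$-separated} if no two distinct elements of it differ by an element of $V$. Taking a maximal such subset shows that a finite set $U$ has a $V$-separated subset of size at least $\cov(U,V)$. We also need Ruzsa's covering lemma \cite[Lemma 2.14]{tv}, which states that
\begin{equation}\label{eq:ruzsa}
\cov(U,V-V)\le|U+V|/|V|.
\end{equation}

A \emph{progression} $P$ in $R$ consists of a finitely generated abelian group $\Lambda$, a norm $|\cdot|$ on $\Lambda\otimes\R$ and an additive homomorphism $\varphi:\Lambda\to R$. Its \emph{rank} is the dimension of $\Lambda\otimes\R$, and for $t>0$ we put
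\[
P(t)=\{\varphi(v):v\in\Lambda,\ |v|\le t\}.
\]
These sets are finite and symmetric, and $P(s)+P(t)\subseteq P(s+t)$. A progression of rank zero is just a finite additive subgroup. The convex coset progressions of \cite{raghavan} are sets of the form $P(1)$, so the two inverse theorems we rely on can be stated as follows.

\begin{theorem}\label{thm:freiman}
Let $X\subseteq R$ be finite and non-empty, with $|X+X|\le K|X|$. Then there is a progression $P$ of rank at most $L$ with $\cov(X,P(1))\le e^L$ and $|P(1)|\le e^L|X|$, where
\begin{enumerate}
\item \textup{(Raghavan \cite[Theorem 1.4]{raghavan})} $L=O(\log K\log\log K)$;
\item \textup{(Gowers--Green--Manners--Tao \cite{ggmt})} if $mR=\{0\}$ then we may instead take $P$ to have rank zero and $L=O(m^3\log K)$.
\end{enumerate}
\end{theorem}

We build new progressions from old ones in four ways. Rescaling the norm gives the \emph{dilate} $t\mapsto P(\lambda t)$. If $\theta:R\to R$ is additive then replacing $\varphi$ by $\theta\varphi$ gives $\theta P$; in particular this defines $aP$ and $Pa$ for $a\in R$. The group $\Lambda\oplus\Lambda'$ with the maximum norm gives the \emph{sum} $P+P'$, for which $(P+P')(t)=P(t)+P'(t)$. Finally, the subgroup $\{(v,v'):\theta\varphi(v)=\varphi'(v')\}$ of $\Lambda\oplus\Lambda'$, with the map $(v,v')\mapsto\varphi(v)$, gives the \emph{restriction} $P\cap\theta^{-1}P'$, for which
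\[
(P\cap\theta^{-1}P')(t)=\{x\in P(t):\theta(x)\in P'(t)\}.
\]
The rank of a sum or restriction is at most the sum of the ranks of $P$ and $P'$.

\begin{lemma}\label{lem:basic}
Let $P$ be a progression of rank at most $d$.
\begin{enumerate}
\item\label{it:cov} We have $\cov(P(t),P(s))\le(1+2t/s)^d$ for all $s,t>0$.
\item\label{it:reg} If $0<\varepsilon\le1$ and $\tau=\varepsilon/(100(d+1))$ then $|P(t+\tau)|\le(1+\varepsilon)|P(t)|$ for some $t\in[\frac18,\frac14-\tau]$.
\item\label{it:res} We have $|(P\cap\theta^{-1}P')(1)|\ge|P(\frac12)|/\cov(\theta P(\frac12),P'(\frac12))$.
\item\label{it:box} If $d\ge2$ then $P(1)$ contains a set
\[
Q=H+\{n_1e_1+\dots+n_re_r:|n_i|\le N_i\}
\]
with $H$ a finite subgroup, $r\le d$, the $N_i$ positive integers, and $|Q|\ge d^{-O(d)}|P(1)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{it:cov}, take a maximal set of $v\in\Lambda$ with $|v|\le t$ whose mutual distances exceed $s$, and compare volumes. Item \eqref{it:reg} is Bourgain's regularity argument \cite{bourgain.ap}: if it failed then $|P(\frac14)|/|P(\frac18)|\ge(1+\varepsilon)^{\lfloor1/8\tau\rfloor}\ge2^{12(d+1)}$, contrary to \eqref{it:cov}. For \eqref{it:res}, take the largest subset of $P(\frac12)$ that $\theta$ maps into one translate of $P'(\frac12)$, and subtract one of its elements.

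For \eqref{it:box}, let $\Lambda_t$ be the set of points of norm at most $t$ in the lattice $\Lambda/\mathrm{torsion}$. By \cite[Lemma 3.33]{tv}, $\Lambda_{1/2}$ contains a generalised arithmetic progression $Q_0$ of rank at most $d$ and size at least $d^{-O(d)}|\Lambda_{1/2}|$. By \eqref{eq:ruzsa} and \eqref{it:cov}, $\Lambda_1$ is covered by $d^{O(d)}$ translates of $Q_0-Q_0$. Take $Q$ to be the image under $\varphi$ of the preimage of $Q_0-Q_0$ in $\Lambda$.
\end{proof}

We call a set $Q$ as in \eqref{it:box} a \emph{box} of rank $r$.

By a \emph{character} we mean an additive homomorphism $\chi:R\to\R/\Z$. The characters form a compact group, with Haar probability measure $\meas$. We write $\|t\|$ for the distance from $t$ to the nearest integer, and $\widehat\mu(\chi)=\sum_x\mu(x)e^{2\pi i\chi(x)}$. The next lemma follows the usual treatment of sets of polynomial growth \cite{green-ruzsa,sanders}.

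\begin{lemma}\label{lem:chars}
Let $C$ be a progression of rank at most $d$, where $d\ge2$, and let $0<\kappa\le\frac18$. Let $\Gamma$ be the set of characters with $\|\chi(x)\|\le\kappa$ for all $x\in C(1)$. Then
\[
\meas(\Gamma)\ge(d/\kappa)^{-O(d)}|C(1)|^{-1}.
\]
Moreover, at most $2/\meas(\Gamma)$ elements $x\in R$ satisfy $\|\chi(x)\|\le\frac18$ for all $\chi\in\Gamma$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:basic} \eqref{it:reg}, applied to a dilate of $C$, gives $t=O(d/\kappa)$ such that $|C(t+1)|\le(1+\kappa)|C(t)|$. Let $\mu$ be the uniform probability measure on $F=C(t)$. For $x\in C(1)$ we have $|F\triangle(F+x)|\le2\kappa|F|$, and so $4\|\chi(x)\||\widehat\mu(\chi)|\le2\kappa$. Thus $\Gamma$ contains every $\chi$ with $|\widehat\mu(\chi)|\ge\frac12$. By Cauchy--Schwarz and Parseval,
\[
|nF|^{-1}\le\int|\widehat\mu|^{2n}\le\meas(\Gamma)+4^{1-n}|F|^{-1}.
\]
Since $|nF|\le(1+2n)^d|F|$, some $n=O(d\log d)$ makes the last term at most $\frac12|nF|^{-1}$. The first claim follows, as $|nF|\le(1+2nt)^d|C(1)|$. For the second, if $U$ is a finite set of such elements $x$ then $|\widehat{1_U}|\ge|U|/\sqrt2$ on $\Gamma$, so Parseval gives $\meas(\Gamma)|U|^2/2\le|U|$.
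\end{proof}

\section{A preliminary structure theorem for approximate rings}\label{sec:prelim}
Theorem \ref{thm:freiman} describes the additive structure of $X$, but the progression it provides knows rather little about multiplication. What survives is the following.

\begin{lemma}\label{lem:start}
Let $X$ be weakly $K$-closed, and let $P_0$ and $L\ge\log K$ be as given by Theorem \ref{thm:freiman}. Put $P(t)=P_0(4t)$. Then $ab\in P(1)$ for at least $e^{-O(L)}|P(1)|^2$ pairs $(a,b)\in P(1)\times P(1)$.
\end{lemma}
\begin{proof}
Both $X$ and $X-X$ are covered by $e^{O(L)}$ translates of $P_0(1)$. Hence there are $x,y,z\in R$ such that $(x+u)(y+v)\in z+P_0(1)$ for $n\ge e^{-O(L)}|P_0(1)|^2$ pairs $(u,v)\in P_0(1)\times P_0(1)$. For each $u$ that occurs, subtract one fixed partner $v$ from all of its partners. This gives $n$ pairs $(u,b)\in P_0(1)\times P_0(2)$ with $(x+u)b\in P_0(2)$. Doing the same in the other variable gives $n$ pairs $(a,b)\in P_0(2)\times P_0(2)$ with $ab\in P_0(4)$. Finally, $|P(1)|\le9^L|P_0(1)|$.
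\end{proof}

The purpose of this section is to pass from many products to all of them.

\begin{prop}\label{prop:prelim}
Let $L\ge3$, and let $P$ be a progression of rank at most $L$ such that $ab\in P(1)$ for at least $e^{-L}|P(1)|^2$ pairs $(a,b)\in P(1)\times P(1)$. Then there exist progressions $E$ and $C$ of rank $O(L\log^2L)$ such that
\begin{enumerate}
\item $E(1)\subseteq P(1)\subseteq C(1)$;
\item $E(1)E(1)\subseteq C(1)$;
\item $|C(1)|\le e^{O(L\log^4L)}|E(1)|$.
\end{enumerate}
If $P$ has rank zero and $mR=\{0\}$ then we may take $E$ and $C$ to have rank zero, with $|C(1)|\le m^{O(1)}e^{O(L)}|E(1)|$.
\end{prop}

For vector spaces over a finite field this amounts to the linear bound for the slice rank of a trilinear form in terms of its analytic rank, due to Adiprasito, Kazhdan and Ziegler \cite{akz} and to Cohen and Moshkovitz \cite{cm}. Lampert \cite{lampert} gave an elementary proof which, like ours, proceeds by fixing coordinates. We need an argument that works for progressions, and so we count the values taken by the product. The first step is a dependent random choice.

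\begin{lemma}\label{lem:drc}
Under the hypotheses of Proposition \ref{prop:prelim} there are progressions $A,B$, of rank at most twice that of $P$, such that $A(t),B(t)\subseteq P(t)$ for all $t$, such that $|A(1)|,|B(1)|\ge e^{-O(L)}|P(1)|$, and such that
\[
\cov(aP(1),P(1))\le e^{O(L)}\quad\text{and}\quad\cov(P(1)b,P(1))\le e^{O(L)}
\]
for all $a\in A(1)$ and $b\in B(1)$.
\end{lemma}
\begin{proof}
By symmetry it is enough to construct $A$. Write $n=|P(1)|$ and $\delta=e^{-L}$. For $b\in P(1)$ let $A^b$ be the restriction with $A^b(t)=\{a\in P(t):ab\in P(t)\}$. The set $V$ of $b\in P(1)$ with $|A^b(1)|\ge\delta n/2$ has size at least $\delta n/2$. For $b\in V$ we have $|A^b(\frac12)|\ge\gamma n$, where $\gamma=5^{-2L}\delta/2$.

Call $a\in P(1)$ \emph{bad} if the set $D_a=\{b\in P(1):ab\in P(1)\}$ has fewer than $\gamma\delta n/8$ elements. If $a$ is not bad then \eqref{eq:ruzsa} shows that $P(1)$ is covered by $e^{O(L)}$ translates of $D_a-D_a$, so that $\cov(aP(1),P(2))\le e^{O(L)}$.

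By double counting, there is some $b\in V$ for which $A^b(1)$ has at most $\gamma n/4$ bad elements. Given $a\in A^b(\frac12)$, we can therefore find $a'\in A^b(\frac12)$ such that neither $a'$ nor $a'+a$ is bad. Since $aP(1)\subseteq(a'+a)P(1)-a'P(1)$, we may take $A(t)=A^b(t/2)$.
\end{proof}

The next lemma says that a product taking few values in each variable separately takes few values altogether.

\begin{lemma}\label{lem:few}
Let $A,B,C$ be progressions, with $A$ and $B$ of rank at most $d$, and put $\tau=1/(100(d+1))$. Suppose that $\cov(aB(1),C(1))\le k$ and $\cov(A(1)b,C(1))\le k$ for all $a\in A(1)$ and $b\in B(1)$. Then $\cov(A(\tau)B(\tau),C(8))\le16k^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:basic} \eqref{it:reg}, choose $s,t\le\frac14-\tau$ with $|A(s+\tau)|\le2|A(s)|$ and $|B(t+\tau)|\le2|B(t)|$. Let $a_1,a_2\in A(s+\tau)$ and $b_1,b_2\in B(t+\tau)$ be independent and uniform, and put $a'=a_1-a_2$ and $b'=b_1-b_2$.

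Fix $a\in A(\tau)$ and $b\in B(\tau)$. By Cauchy--Schwarz, at least $|A(s)|^2/k$ pairs $(x,y)\in A(s)\times A(s)$ have $(x-y)b\in C(2)$. Considering the events $(a_1,a_2)=(x+a,y)$, we see that $(a'-a)b\in C(2)$ with probability at least $1/4k$. In the same way, conditional on any value of $a'$, we have $a'(b'-b)\in C(2)$ with probability at least $1/4k$. Thus $a'b'\in ab+C(4)$ with probability at least $1/16k^2$. These events are disjoint as $ab$ ranges over a $C(8)$-separated set, and the lemma follows.
\end{proof}

The main step is to show that the number of values can always be reduced. Given progressions $A,B,C$ and finite sets $U,V\subseteq R$, repeated restriction defines progressions with
\[
A^V(t)=\{a\in A(t):aV\subseteq C(t)\},\qquad B^U(t)=\{b\in B(t):Ub\subseteq C(t)\}.
\]

\begin{lemma}\label{lem:decrement}
Let $A,B,C,d,\tau$ be as in the first sentence of Lemma \ref{lem:few}, and suppose that $\nu=\cov(A(1)B(1),C(1))\ge2^{11}$. Let $A^+,B^+$ be progressions with $A(t)\subseteq A^+(t)$ and $B(t)\subseteq B^+(t)$ for all $t$. Then one of the following holds.
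\begin{enumerate}[label=(\alph*)]
\item\label{it:a} There are $U\subseteq A(1)$ and $V\subseteq B(1)$, each of size at most $3$, such that
\[
\cov\big(A^V(\tfrac13)B^U(\tfrac13),C(6)\big)\le\nu^{7/8}.
\]
\item\label{it:b} There are $a_1,\dots,a_7\in A(1)$ and $b_1,\dots,b_7\in B(1)$ such that $C'=C+\sum a_iB^++\sum A^+b_i$ satisfies
\[
\cov\big(A(\tau/3)B(\tau/3),C'(384)\big)\le\nu^{7/8}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that \ref{it:a} fails. For each $U,V$ of size at most $3$ fix a $C(6)$-separated subset $T_{U,V}$ of $A^V(\frac13)B^U(\frac13)$ of size greater than $\nu^{7/8}$, and fix a factorisation $\alpha\beta$ of each of its elements with $\alpha\in A^V(\frac13)$ and $\beta\in B^U(\frac13)$. Let $F$ be a set of size $\nu$ with $A(1)B(1)\subseteq F+C(1)$.

We claim that every $C(48)$-separated subset $W$ of the sumset $8(A(\frac13)B(\frac13))$ has size less than $\nu^2$. For each $w\in W$ fix an expression $w=\sum_{i=1}^8x_iy_i$ with $x_i\in A(\frac13)$ and $y_i\in B(\frac13)$. Put $\alpha_0=\beta_0=\alpha_8=\beta_8=0$, and for $i=1,\dots,7$ in turn choose $\alpha_i\beta_i\in T_{U_i,V_i}$, where
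\[
U_i=\{x_i,x_{i+1},\alpha_{i-1}\},\qquad V_i=\{y_i,y_{i+1},\beta_{i-1}\}.
\]
For $i=1,\dots,8$ the element $w_i=x_iy_i-\alpha_{i-1}\beta_{i-1}+\alpha_i\beta_i$ differs from
\[
(x_i-\alpha_{i-1}+\alpha_i)(y_i+\beta_{i-1}+\beta_i)\in A(1)B(1)
\]
by six cross terms, each of which lies in $C(\frac13)$ by our choices. Hence $w_i\in f_i+C(3)$ for some $f_i\in F$. Since $w=\sum w_i\in\sum f_i+C(24)$, the sequence $(f_i)$ determines $w$. As the sets $T_{U,V}$ are $C(6)$-separated, it then determines $\alpha_1\beta_1,\dots,\alpha_7\beta_7$ one after another. Therefore $|W|\nu^{49/8}\le\nu^8$, which proves the claim.

Now put $C_0=C$, and for as long as possible choose $a_j\in A(\frac13)$ with
\[
\cov(a_jB(\tfrac13),C_{j-1}(48))>\nu^{1/4},
\]
setting $C_j=C_{j-1}+a_jB^+$. Each link in this chain contributes growth. Indeed, let $W_j\subseteq a_jB(\frac13)$ be $C_{j-1}(48)$-separated and of size greater than $\nu^{1/4}$. If two different elements of $W_1\times\dots\times W_8$ had sums differing by an element of $C(48)$, then their entries in the last coordinate $j$ at which they disagree would differ by an element of $C_{j-1}(48)$. This is impossible, so if the chain had eight links then $W_1+\dots+W_8$ would contradict the claim. The process therefore stops after at most seven steps, and we set any unused $a_j$ to zero.

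Choosing the $b_j$ symmetrically, we find that $aB(\frac13)$ and $A(\frac13)b$ are each covered by at most $\nu^{1/4}$ translates of $C'(48)$, for all $a\in A(\frac13)$ and $b\in B(\frac13)$. Lemma \ref{lem:few}, applied to dilates, gives \ref{it:b}, because $16\nu^{1/2}\le\nu^{7/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prelim}]
Write $\ell=\log L$, and let $A_0,B_0$ be given by Lemma \ref{lem:drc}. By Lemma \ref{lem:few}, the dilates $A(t)=A_0(\tau t)$, $B(t)=B_0(\tau t)$ and $C(t)=P(8t)$ satisfy $\nu=\cov(A(1)B(1),C(1))\le e^{O(L)}$ for some $\tau\gg1/L$. Apply Lemma \ref{lem:decrement} repeatedly with $A^+=B^+=P$, each time replacing $A,B,C$ by the three dilated progressions appearing in its conclusion. After $O(\ell)$ steps we have $\nu<2^{11}$. At every stage $A(t)\subseteq A_0(t)$, $B(t)\subseteq B_0(t)$ and $P(t)\subseteq C(t)$.

Each step adds at most $14L$ to the rank of $C$, which therefore remains $O(L\ell)$. It follows that the ranks of $A$ and $B$ remain $O(L\ell^2)$. For $b\in B(1)$ we have
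\[
\cov(A(\tfrac12)b,C(\tfrac12))\le\cov(P(1)b,P(\tfrac12))\le e^{O(L)},
\]
and likewise on the other side. By Lemma \ref{lem:basic} \eqref{it:cov} and \eqref{it:res}, each step therefore shrinks $|A(1)|$ and $|B(1)|$ by a factor of at most $e^{O(L\ell^3)}$. At the end both are at least $e^{-O(L\ell^4)}|P(1)|$.

The final set $C(1)$ lies in a sum of $O(\ell)$ sets of the form $P(t)$, $aP(t)$ or $P(t)b$, with $t=L^{O(1)}$, $a\in A_0(1)$ and $b\in B_0(1)$. Each of these is covered by $e^{O(L\ell)}$ translates of $P(1)$, so $|C(1)|\le e^{O(L\ell^2)}|P(1)|$. We have $A(1)B(1)\subseteq F+C(1)$ with $|F|<2^{11}$. Adding to $C$ the rank-one progression $\{nf:|n|\le t\}$ for each $f\in F$, we obtain $A(1)B(1)\subseteq C(1)$ at the cost of a constant in the rank and a constant factor in the size.

Let $E$ be the restriction with $E(t)=A(t)\cap B(t)$. By \eqref{eq:ruzsa} we have $\cov(A(\frac12),B(\frac12))\le|P(1)|/|B(\frac14)|$, so Lemma \ref{lem:basic} \eqref{it:res} gives $|E(1)|\ge e^{-O(L\ell^4)}|P(1)|$, as required.

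If $P$ has rank zero, we run the same iteration with $A^+=A$ and $B^+=B$. All the progressions are then finite subgroups, and dilation has no effect. For $a\in A$ and $b\in B$ the groups $aB$ and $Ab$ have at most $\nu$ elements modulo $C$, so a step changes each of $|A|,|B|,|C|$ by a factor of at most $\nu^{14}$. As $\log\nu$ decreases geometrically, the total change is $e^{O(L)}$. At the end we add to $C$ the subgroup generated by $F$, which has size $m^{O(1)}$, and note that $|A\cap B|\ge|A||B|/|P|$.
\end{proof}

When $E$ and $C$ are subgroups, a subring can be extracted from them by Kemperman's transform \cite{kemperman}. The following lemma adapts its linear versions \cite{el,bl} so that no element need be invertible.

\begin{lemma}\label{lem:kemperman}
Let $E\subseteq C$ be finite additive subgroups of $R$ with $EE\subseteq C$. Then $C$ contains a subring $S$ with $[C:S]\le[C:E]^2$.
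\end{lemma}
\begin{proof}
Among pairs $(A,B)$ of subgroups of $C$ with $AB\subseteq C$, choose one with $|A||B|$ maximal and, subject to this, with $|A|$ maximal. For $z\in A\cap B$ the pairs
\[
\big(A+Az,\ \{b\in B:zb\in B\}\big)\qquad\text{and}\qquad\big(\{a\in A:az\in A\},\ B+zB\big)
\]
are of the same kind, by associativity. We have $|A+Az|\,|\{a\in A:az\in A\}|=|A|^2$, and similarly for $B$. Both new pairs therefore attain the maximum of $|A||B|$, and so $Az\subseteq A$. It follows that the ring $S$ generated by $A\cap B$ lies in $A$. Finally, $|A\cap B|\ge|A||B|/|C|\ge|E|^2/|C|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $X$ be weakly $K$-closed. The second part of Theorem \ref{thm:freiman}, Lemma \ref{lem:start} and Proposition \ref{prop:prelim} give subgroups $E\subseteq C$ with $EE\subseteq C$ such that $[C:E]$, $\cov(X,C)$ and $|C|/|X|$ are all at most $K^{O(m^3)}$. The subring given by Lemma \ref{lem:kemperman} has the required properties.
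\end{proof}

\section{Gaussian measures on progressions}\label{sec:gauss}
The proof of Lemma \ref{lem:kemperman} rests on an exact identity between the sizes of a sum and an intersection. For progressions this identity holds only up to a factor exponential in the rank. Moreover, the transform doubles the rank, and may have to be applied many times. We avoid both problems by measuring size with a Gaussian weight. None of the statements in this section depends on the rank.

For a discrete set $\Omega$ in a Euclidean space write $\rho(\Omega)=\sum_{v\in\Omega}e^{-\pi|v|^2}$, and for a discrete subgroup $\Lambda$ put $g_\Lambda(x)=\rho(\Lambda+x)/\rho(\Lambda)$. Pairing $v$ with $-v$ shows that $g_\Lambda(x)\ge e^{-\pi|x|^2}$. Regev and Stephens-Davidowitz \cite[Theorem 2.1]{rs} proved that $g_\Lambda(x)^2g_\Lambda(y)^2\le g_\Lambda(x+y)g_\Lambda(x-y)$. They state this for lattices of full rank, but components orthogonal to $\Lambda$ contribute equally to the two sides. In particular,
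\begin{equation}\label{eq:rs}
2g_\Lambda(x)g_\Lambda(y)\le g_\Lambda(x+y)+g_\Lambda(x-y).
\end{equation}
The next lemma is essentially a combination of \cite[Propositions 4.2 and 4.3]{rs}.

\begin{lemma}\label{lem:mono}
Let $T:V\to V'$ be a linear map of norm at most $1$ between Euclidean spaces, and let $\Lambda\subseteq V$ and $\Lambda'\subseteq V'$ be discrete subgroups with $T\Lambda\subseteq\Lambda'$. Then $g_\Lambda(x)\le g_{\Lambda'}(Tx)$ for all $x\in V$.
\end{lemma}
\begin{proof}
Embed $V$ isometrically in $V'\oplus V$ by $x\mapsto(Tx,(1-T^*T)^{1/2}x)$. Then $\Lambda$ becomes a subgroup of $\Omega=\Lambda'\times V$. With the product of counting measure and Lebesgue measure on $\Omega$, we have $\int_{\Omega/\Lambda}\rho(\Lambda+y\pm x)\,dy=\rho(\Lambda'+Tx)$. Integrating \eqref{eq:rs} over $y\in\Omega/\Lambda$ thus gives $g_\Lambda(x)\rho(\Lambda')\le\rho(\Lambda'+Tx)$.
\end{proof}

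By a \emph{Gaussian} we mean a progression $\cG=(\Lambda,|\cdot|,\varphi)$ whose norm is Euclidean. We define
\[
\mu_\cG(x)=\frac{\rho(\varphi^{-1}(x))}{\rho(\Lambda)},\qquad f_\cG(x)=\frac{\mu_\cG(x)}{\mu_\cG(0)},\qquad s(\cG)=-\log\mu_\cG(0),
\]
where $\rho$ sums over elements of $\Lambda$, so that torsion is counted with multiplicity. Thus $\mu_\cG$ is a symmetric probability measure on $R$, and $s(\cG)$ will play the role of the logarithm of the size of $\cG$. Identifying $\ker\varphi$ with its image in $\Lambda\otimes\R$, we have
\begin{equation}\label{eq:primal}
f_\cG(\varphi(u))=g_{\ker\varphi}(u)\ge e^{-\pi|u|^2}.
\end{equation}
If $\chi\varphi$ is non-trivial on the torsion of $\Lambda$ then $\widehat\mu_\cG(\chi)=0$. Otherwise $\chi\varphi(v)\equiv\langle y,v\rangle\pmod1$ for some $y\in\Lambda\otimes\R$, and Poisson summation gives
\begin{equation}\label{eq:dual}
\widehat\mu_\cG(\chi)=g_{\Lambda^*}(y)\ge e^{-\pi|y|^2},
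\end{equation}
where $\Lambda^*$ is the dual lattice. In particular $\widehat\mu_\cG\ge0$, and so $f_\cG\le1$.

Sums and restrictions of Gaussians are defined as in Section \ref{sec:background}, except that \emph{we now use the Euclidean norm on $\Lambda\oplus\Lambda'$}. We write $n\cG$ for the $n$-fold sum, and $\cA\cap\cB$ for the restriction in which $\theta$ is the identity. Since $\mu_{\cA+\cB}=\mu_\cA*\mu_\cB$, we have
\begin{equation}\label{eq:incr}
e^{s(\cA)-s(\cA+\cB)}=\sum_x\mu_\cB(x)f_\cA(x).
\end{equation}
The reason for using Gaussians is the identity
\begin{equation}\label{eq:modular}
s(\theta\cA+\cB)+s(\cA\cap\theta^{-1}\cB)=s(\cA)+s(\cB).
\end{equation}
To check it, let $\Lambda$ be the group underlying $\cA\cap\theta^{-1}\cB$. Then
\[
\mu_{\theta\cA+\cB}(0)=\frac{\rho(\Lambda)}{\rho(\Lambda_\cA)\rho(\Lambda_\cB)},\qquad
\mu_{\cA\cap\theta^{-1}\cB}(0)=\frac{\rho(\ker\varphi_\cA)\rho(\ker\varphi_\cB)}{\rho(\Lambda)},
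\]
and the product of these is $\mu_\cA(0)\mu_\cB(0)$.

The condition $AB\subseteq C$ is replaced by the following. A pair $(\cA,\cB)$ of Gaussians is \emph{$\kappa$-small} for a character $\chi$ if there is a real bilinear form $\beta$ on $(\Lambda_\cA\otimes\R)\times(\Lambda_\cB\otimes\R)$ with $|\beta(v,u)|\le\kappa|v||u|$ such that
\[
\chi(\varphi_\cA(v)\varphi_\cB(u))\equiv\beta(v,u)\pmod1\qquad(v\in\Lambda_\cA,\ u\in\Lambda_\cB).
\]
For $z\in R$ we write $r_z(x)=xz$ and $l_z(x)=zx$, so that $\chi r_z$ and $\chi l_z$ are again characters.

\begin{lemma}\label{lem:gauss}
Let $\cA,\cB$ be Gaussians, let $\chi$ be a character and let $x,z\in R$.
\begin{enumerate}
\item\label{it:restrict} Every restriction $\cE=\cA\cap\theta^{-1}\cB$ satisfies $\widehat\mu_\cE(\chi)\ge\widehat\mu_\cA(\chi)$.
\item\label{it:transfer} If $(\cA,\cB)$ is $1$-small for $\chi$ then $\widehat\mu_\cA(\chi r_z)\ge f_\cB(z)$ and $\widehat\mu_\cB(\chi l_z)\ge f_\cA(z)$.
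\item\label{it:uncert} We have $\widehat\mu_\cA(\chi)(1-\cos2\pi\chi(x))\le6(1-f_\cA(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{it:restrict} we may assume that $\widehat\mu_\cA(\chi)>0$. The projection $\Lambda_\cE\to\Lambda_\cA$ has norm at most $1$, and its adjoint maps $\Lambda_\cA^*$ into $\Lambda_\cE^*$. Apply Lemma \ref{lem:mono} to the adjoint and use \eqref{eq:dual}.

For the first inequality in \eqref{it:transfer} we may assume that $z=\varphi_\cB(u)$ for some $u$, since otherwise $f_\cB(z)=0$. Define $T$ by $\langle Tu,v\rangle=\beta(v,u)$. This map has norm at most $1$ and sends $\ker\varphi_\cB$ into $\Lambda_\cA^*$. By \eqref{eq:primal}, Lemma \ref{lem:mono} and \eqref{eq:dual},
\[
f_\cB(z)=g_{\ker\varphi_\cB}(u)\le g_{\Lambda_\cA^*}(Tu)=\widehat\mu_\cA(\chi r_z).
\]
The second inequality is symmetric.

For \eqref{it:uncert}, write $g=\widehat\mu_\cA$ and $F(\psi)=1-\cos2\pi\psi(x)$. By \eqref{eq:rs} and \eqref{eq:dual}, for every character $\psi$ there is a choice of sign with $g(\psi\pm\chi)\ge g(\chi)g(\psi)$. For either sign we have $F(\chi)\le2F(\psi)+2F(\psi\pm\chi)$. Hence
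\[
g(\chi)F(\chi)g(\psi)\le2(gF)(\psi)+2(gF)(\psi+\chi)+2(gF)(\psi-\chi).
\]
Now integrate over $\psi$, using $\int g=\mu_\cA(0)$ and $\int gF=\mu_\cA(0)-\mu_\cA(x)$.
\end{proof}

Kemperman's transform preserves smallness with no loss at all.

\begin{lemma}\label{lem:transform}
Suppose that $(\cA,\cB)$ is $\kappa$-small for $\chi$. Then for every $z\in R$ so are
\begin{equation}\label{eq:moves}
(\cA+\cA z,\ \cB\cap l_z^{-1}\cB)\qquad\text{and}\qquad(\cA\cap r_z^{-1}\cA,\ \cB+z\cB).
\end{equation}
Moreover, if $\cE=\cA\cap\cB$ then $(n\cA,j\cE)$ and $(j\cE,n\cB)$ are $\kappa\sqrt{nj}$-small for $\chi$.
\end{lemma}
\begin{proof}
Let $(v,v')$ and $(u,u')$ lie in the groups underlying the first pair in \eqref{eq:moves}, so that $z\varphi_\cB(u)=\varphi_\cB(u')$. The product of their images is
\[
(\varphi_\cA(v)+\varphi_\cA(v')z)\varphi_\cB(u)=\varphi_\cA(v)\varphi_\cB(u)+\varphi_\cA(v')\varphi_\cB(u').
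\]
We may therefore use the form $\beta(v,u)+\beta(v',u')$, which has norm at most $\kappa$ by Cauchy--Schwarz. The second pair is symmetric. For $(n\cA,j\cE)$ we use $\beta(v_1+\dots+v_n,u_1+\dots+u_j)$, where the $u_i$ are the $\Lambda_\cB$-components of the $j$ elements of $\Lambda_\cE$. The last pair is again symmetric.
\end{proof}

\section{A contracting norm}\label{sec:norm}
Given a non-empty set $\Gamma'$ of characters, we call $N(x)=\sup_{\chi\in\Gamma'}\|\chi(x)\|$ a \emph{Bohr norm}, and we write $U(t)=\{x\in R:N(x)\le t\}$ for its balls. It is symmetric and subadditive, and $U(0)$ is an additive subgroup, which may be non-trivial. In this section we prove the following substitute for Lemma \ref{lem:kemperman}.

\begin{prop}\label{prop:norm}
Let $\Delta$ be larger than a suitable absolute constant. Let $C$ be a progression and $Q$ a box, both of rank at most $\Delta$, such that $Q\cup QQ\subseteq C(1)$ and $|C(1)|\le e^\Delta|Q|$. Then there exist a Bohr norm $N$ and a finite set $Z\subseteq U(\Delta^{-3})$ such that
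\begin{enumerate}
\item\label{it:upper} $|U(\frac1{10})+C(1)|\le\Delta^{O(\Delta)}|C(1)|$;
\item\label{it:lower} $|Z|\ge\Delta^{-O(\Delta)}|C(1)|$;
\item\label{it:contract} $N(xz)\le\frac12N(x)$ for all $x\in U(\frac1{10})$ and $z\in Z$.
\end{enumerate}
\end{prop}

We shall apply the transform \eqref{eq:moves} until it has almost no effect. Each application will do a little damage to the Fourier coefficients that keep our Gaussians close to $C$, so we have to show that the process stops in time.

\begin{proof}
Put
\[
\eta=\Delta^{-7},\quad k=\Delta^{10},\quad\varepsilon=\Delta^{-11},\quad\alpha_0=\Delta^{-12},\quad n=\Delta^{41},\quad\kappa=\Delta^{-26},
\]
assuming as we may that $\Delta$ is an integer. Let $\Gamma$ be the set of characters with $\|\chi(x)\|\le\kappa/\Delta$ on $C(1)$, and put $\sigma=\log(2/\meas(\Gamma))$. Lemma \ref{lem:chars} gives
\begin{equation}\label{eq:sigma}
|C(1)|\le e^\sigma\le\Delta^{O(\Delta)}|C(1)|.
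\end{equation}
Define the \emph{deficit} of a Gaussian to be $d(\cG)=\sigma-s(\cG)$. Since $\mu_\cG(0)=\int\widehat\mu_\cG$ and $\widehat\mu_\cG\ge0$,
\begin{equation}\label{eq:deficit}
\widehat\mu_\cG\ge\tfrac12\text{ on }\Gamma\quad\Longrightarrow\quad d(\cG)\ge0.
\end{equation}
Call a pair $(\cA,\cB)$ \emph{$i$-good} if for every $\chi\in\Gamma$ it is $\kappa$-small and satisfies $\widehat\mu_\cA(\chi),\widehat\mu_\cB(\chi)\ge e^{-i/n}$. We shall only consider $i\le\Delta^{30}$, in which case $e^{-i/n}\ge1-\varepsilon$.

\medskip\noindent\emph{The initial pair.}
Write $Q$ as in Lemma \ref{lem:basic} \eqref{it:box}. Let $\cG_0$ be the Gaussian on $H\oplus\Z^r$ with $\varphi(h,v)=h+\sum v_ie_i$ and $|(h,v)|^2=\sum(v_i/N_i)^2$. Let $\chi\in\Gamma$. The only subgroup of $\R/\Z$ on which $\|\cdot\|\le\frac18$ is the trivial one, so $\chi$ vanishes on $H$, and on $Hq$ and $qH$ for all $q\in Q$. If $\|jt\|\le\delta\le\frac18$ for $j=1,\dots,J$ then $\|t\|\le\delta/J$. Applying this once and twice, respectively, gives
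\[
\|\chi(e_i)\|\le\frac\kappa{\Delta N_i},\qquad\|\chi(e_ie_j)\|\le\frac\kappa{\Delta N_iN_j}.
\]
Lifting these values to the nearest real numbers to $0$, we see that $(\cG_0,\cG_0)$ is $\kappa$-small for $\chi$, and by \eqref{eq:dual} that $\widehat\mu_{\cG_0}(\chi)\ge e^{-\pi\kappa^2}\ge e^{-1/n}$. Thus $(\cG_0,\cG_0)$ is $1$-good.

By \eqref{eq:primal} we have $f_{\cG_0}\ge e^{-\pi\Delta}$ on $Q$, so $s(\cG_0)\ge\log|Q|-\pi\Delta$. It follows from \eqref{eq:sigma} that $d(\cG_0)\le W$ for some $W=O(\Delta\log\Delta)$, and we may assume that $1\le W\le\Delta^2/6$. Define
\[
\Phi(\cA,\cB)=(W+d(\cA))(W+d(\cB)).
\]
Then $\Phi(\cG_0,\cG_0)\le4W^2$, whereas $\Phi\ge W^2$ for every good pair, by \eqref{eq:deficit}.

\medskip\noindent\emph{The multipliers.}
Let $(\cA,\cB)$ be $i$-good, with $i<\Delta^{30}$ and $\Phi(\cA,\cB)\le4W^2$. Then $d(\cA),d(\cB)\le3W$. Put $\cE=\cA\cap\cB$. We have $d(\cA+\cB)\ge0$ by \eqref{eq:deficit}, and so \eqref{eq:modular} gives $d(\cE)\le6W\le\Delta^2$. By Lemma \ref{lem:gauss} \eqref{it:restrict}, for every character $\chi$ and every $j\le k+1$ we have
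\begin{equation}\label{eq:jE}
\widehat\mu_\cA(\chi)\ge1-\varepsilon\quad\Longrightarrow\quad\widehat\mu_{j\cE}(\chi)\ge(1-\varepsilon)^{k+1}\ge\tfrac12.
\end{equation}
In particular $d((k+1)\cE)\ge0$, so there is some $j\le k$ with $s((j+1)\cE)-s(j\cE)\le\Delta^2/k\le\eta/2$. Define
\[
Z=\{z\in R:f_{j\cE}(z)\ge1-\eta\},
\]
which is a finite set. By \eqref{eq:incr} and Markov's inequality we have $\mu_\cE(Z)\ge\frac12$. Since $\mu_\cE\le\mu_\cE(0)$, this gives
\begin{equation}\label{eq:Z}
|Z|\ge\tfrac12e^{\sigma-6W}.
\end{equation}

Let $z\in Z$ and $\chi\in\Gamma$. As $\kappa\sqrt{nk}\le1$, Lemma \ref{lem:transform} and Lemma \ref{lem:gauss} \eqref{it:transfer} show that
\[
\widehat\mu_\cA(\chi r_z)^n=\widehat\mu_{n\cA}(\chi r_z)\ge f_{j\cE}(z)\ge\tfrac12.
\]
Hence $\widehat\mu_{\cA+\cA z}(\chi)=\widehat\mu_\cA(\chi)\widehat\mu_\cA(\chi r_z)\ge e^{-(i+1)/n}$, and the same holds for $\cB+z\cB$. Together with Lemma \ref{lem:gauss} \eqref{it:restrict} and Lemma \ref{lem:transform}, this shows that both pairs in \eqref{eq:moves} are $(i+1)$-good.

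\medskip\noindent\emph{The iteration.}
Suppose that some $z\in Z$ has $\alpha=s(\cA+\cA z)-s(\cA)>\alpha_0$. Put $\alpha'=s(\cB+z\cB)-s(\cB)$, $p=W+d(\cA)$ and $q=W+d(\cB)$. By \eqref{eq:modular}, the values of $\Phi$ at the two pairs in \eqref{eq:moves} are $(p-\alpha)(q+\alpha')$ and $(p+\alpha)(q-\alpha')$. Both are positive, and since $p\le4W$ their product is
\[
(p^2-\alpha^2)(q^2-\alpha'^2)\le(pq)^2\Big(1-\frac{\alpha_0^2}{16W^2}\Big).
\]
So one of the two pairs has $\Phi$ smaller than $\Phi(\cA,\cB)$ by a factor of at least $\exp(\alpha_0^2/32W^2)$, and we pass to that pair. Starting from $(\cG_0,\cG_0)$, this can happen at most $32W^2\alpha_0^{-2}\log4<\Delta^{29}$ times. We thus arrive at a good pair $(\cA,\cB)$, with associated $\cE$, $j$ and $Z$, such that
\begin{equation}\label{eq:stop}
s(\cA+\cA z)-s(\cA)\le\alpha_0\qquad\text{for all }z\in Z.
\end{equation}

\medskip\noindent\emph{The norm.}
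Let $N$ be the Bohr norm defined by $\Gamma'=\{\chi:\widehat\mu_\cA(\chi)\ge1-\varepsilon\}$. Since $\Gamma\subseteq\Gamma'$, every $\chi\in\Gamma$ has $\|\chi\|\le\frac18$ on $U(\frac1{10})+C(1)$. Conclusion \eqref{it:upper} therefore follows from Lemma \ref{lem:chars}, and conclusion \eqref{it:lower} from \eqref{eq:sigma} and \eqref{eq:Z}.

Let $\chi\in\Gamma'$ and $z\in Z$. By \eqref{eq:jE} and Lemma \ref{lem:gauss} \eqref{it:uncert}, applied to $j\cE$, we have
\[
8\|\chi(z)\|^2\le1-\cos2\pi\chi(z)\le12\eta.
\]
Hence $Z\subseteq U(\Delta^{-3})$. Next, average Lemma \ref{lem:gauss} \eqref{it:uncert} for $\cA$ over $x$ drawn from $\mu_{\cA z}$. By \eqref{eq:incr} and \eqref{eq:stop} this gives
\[
1-\widehat\mu_\cA(\chi r_z)\le12\alpha_0\le\varepsilon/4.
\]
As $1-\cos2t\le4(1-\cos t)$, it follows that both $\chi r_z$ and $2\chi r_z$ lie in $\Gamma'$. If $N(x)\le\frac1{10}$ then the first of these facts gives $\|\chi(xz)\|\le\frac1{10}$, and the second then gives
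\[
2\|\chi(xz)\|=\|2\chi(xz)\|\le N(x).
\]
This proves \eqref{it:contract}.
\end{proof}

\section{Arbitrary rings}\label{sec:general}
For a ring $S$ we write $S^{(k)}$ for the ideal additively generated by all products of $k$ elements of $S$. The following lemma is the ring-theoretic form of the chain argument of \cite[\S\S3--4]{tointon}, with annihilators in place of a central series. A link of the chain that caused no growth would yield a subgroup inside a small ball, and any such subgroup is absorbed into $U(0)$. Because addition is commutative, the remaining links cause exponential growth, whereas Gleason's lemma gives linear growth in a group.

\begin{lemma}\label{lem:chain}
Let $N$ be a Bohr norm with $U(\frac1{10})$ finite, let $\delta>0$, and let $Z\subseteq U(\delta)$ be such that $N(xz)\le\frac12N(x)$ for all $x\in U(\frac1{10})$ and $z\in Z$. Let $k$ be a positive integer with
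\[
(3k+1)\delta\le\tfrac1{10}\qquad\text{and}\qquad2^k|U(\delta)|>|U(\tfrac1{10})|.
\]
Then the ring $S$ generated by $Z$ satisfies $S^{(k)}\subseteq U(0)$.
\end{lemma}
\begin{proof}
By a \emph{word} of length $i$ we mean a product of $i$ elements of $Z$. Such a word lies in $U(2^{1-i}\delta)$. Since $U(\frac1{10})$ is finite, all sufficiently long words lie in $U(0)$. We must show that this holds for all words of length at least $k$. Suppose not, and let $z_1\cdots z_c$ be a word of greatest length outside $U(0)$, so that $c\ge k$.

Put $J_0=U(0)$, and let $J_i$ be the group of $x\in R$ such that $xw\in U(0)$ for every word $w$ of length $i$. Since $U(0)Z\subseteq U(0)$, we have $J_0\subseteq J_1\subseteq\cdots$. For $0\le i<k$ the element $x_i=z_1\cdots z_{c-i}$ lies in $J_{i+1}\cap U(\delta)$, by the maximality of $c$.

We claim that $\Z x_i\not\subseteq J_i+U(2\delta)$. Otherwise, multiplying on the right by the remaining $i$ letters would give $\Z z_1\cdots z_c\subseteq U(2\delta)$. Each character defining $N$ would then map this subgroup into a short arc, and hence to zero, contradicting $z_1\cdots z_c\notin U(0)$.

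The first positive multiple of $x_i$ outside $J_i+U(2\delta)$ lies in $J_i+U(3\delta)$. Subtracting an element of $J_i$ from it, we obtain
\[
h_i\in(J_{i+1}\cap U(3\delta))\setminus(J_i+U(2\delta)).
\]
For $T\subseteq\{0,\dots,k-1\}$ the sets $\sum_{i\in T}h_i+U(\delta)$ all lie in $U(\frac1{10})$. They are also disjoint. Indeed, if the sets for $T\ne T'$ met, then the largest $i\in T\triangle T'$ would satisfy $h_i\in J_i+U(2\delta)$. Thus $2^k|U(\delta)|\le|U(\frac1{10})|$, contrary to the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be weakly $K$-closed. The first part of Theorem \ref{thm:freiman} and Lemma \ref{lem:start} give a progression $P$ satisfying the hypotheses of Proposition \ref{prop:prelim} with $L=O(\log K\log\log K)$, and such that $\cov(X,P(1))\le e^L$ and $|P(1)|\le e^L|X|$. Let $E$ and $C$ be given by that proposition, and let $Q\subseteq E(1)$ be given by Lemma \ref{lem:basic} \eqref{it:box}. Then $C$ and $Q$ satisfy the hypotheses of Proposition \ref{prop:norm} with $\Delta=O(L\log^4L)$. Let $N$ and $Z$ be as in its conclusion.

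Since $Z\subseteq U(\Delta^{-3})$, we have $|U(\frac1{10})|\le\Delta^{O(\Delta)}|U(\Delta^{-3})|$. Lemma \ref{lem:chain} therefore applies with $\delta=\Delta^{-3}$ and some $k=O(\Delta\log\Delta)$. Let $S$ be the ring generated by $Z$, and put $I=S^{(k)}\subseteq U(0)$. Then $I$ is a finite ideal of $S$, and $S/I$ is nilpotent of class less than $k$.

The set $X$ is covered by $e^L$ translates of $C(1)$, and \eqref{eq:ruzsa} gives
\[
\cov(C(1),S)\le\cov(C(1),Z-Z)\le\frac{|C(1)+U(\frac1{10})|}{|Z|}\le\Delta^{O(\Delta)}.
\]
Moreover,
\[
|X+I|\le e^L|C(1)+U(\tfrac1{10})|\le\Delta^{O(\Delta)}|C(1)|\le\Delta^{O(\Delta)}|X|.
\]
The theorem follows, since $\Delta\log\Delta=O(\log K(\log\log K)^6)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Let $S,I,M$ be given by Theorem \ref{thm:main}, so that $S^{(k)}\subseteq I$ for some $k\le1+\log M$. If $mR=\{0\}$, use Theorem \ref{thm:char} instead, with $I=S$, $k=1$ and $M=K^{O(m^3)}$. Put $Y=(X+X)\cap S$ and $J=\langle Y\rangle^{(k)}\subseteq I$.

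The intersection of a translate of $X$ with a coset of $S$ lies in a translate of $Y$, so $\cov(X,Y)\le M$, while $\cov(Y,X)\le K$. The sets $Y+Y\subseteq4X$ and $YY\subseteq4(XX)$ lie in $S$ and are covered by $K^3$ and $K^7$ translates of $X$, respectively. Hence $Y$ is a $2K^7$-approximate subring.

It remains to bound $N_3$. Put $T_n=J\cap Y_n$. By \eqref{eq:ruzsa}, $J$ is covered by $KM$ translates of $X$, so $|T_0|\ge|J|/KM$. Let $n\ge\log_2k$, so that $T_n$ contains every product of $k$ elements of $Y$. If $T_{n+2}\subseteq T_n+T_n$ then $T_{n+2}=T_{n+1}$. In that case $T_{n+1}$ is a subgroup closed under multiplication by $Y$, and so equals $J$. Otherwise, pick $x\in T_{n+2}\setminus(T_n+T_n)$. The sets $T_n$ and $x+T_n$ are disjoint, so $|T_{n+3}|\ge2|T_n|$. This second case can occur for only $O(\log KM)$ values of $n$, and so $J\subseteq Y_n$ for some $n=O(\log KM)$.
\end{proof}

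\section{Sums and products}\label{sec:sp}
\begin{proof}[Proof of Corollary \ref{cor:sp}]
Put $K=|X|^{c\varepsilon/(\log\log|X|)^6}$, which is at least $16$ when $|X|$ is large, and suppose that $|X+X+XX|\le K|X|$. Then $|X+X|\le K|X|$, and $XX$ is covered by $K$ translates of $X-X$ by \eqref{eq:ruzsa}. Thus $X$ is weakly $K$-closed. If $c$ is small enough then Theorem \ref{thm:main} applies with $M\le|X|^\varepsilon$. When $mR=\{0\}$ we take $K=|X|^{c\varepsilon/m^3}$ and use Theorem \ref{thm:char}.

Suppose finally that $R$ has no non-zero nilpotent elements. The finite ring $I$ is then a product of fields, so it has an identity $e$, where $e=0$ if $I=\{0\}$. Given $x\in S$, the element $y=x-xe$ satisfies $ye=0$. Some power $y^k$ lies in $I$, and so $y^k=y^ke=0$. Hence $y=0$ and $x=xe\in I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:units}]
By Cauchy--Schwarz, the equation $ab=cd$ has at least $|A|^3/K$ solutions in $A$. Fix a value of $c$ occurring in at least $|A|^2/K$ of them, and then a value $b_0$ of $b$ occurring in at least $|A|/K$ of those. The sets $A_1=c^{-1}A$ and $A_2=Ab_0^{-1}$ both have additive doubling at most $K$, and $A_0=A_1\cap A_2$ has size at least $|A|/K$. Ruzsa's triangle inequality \cite[Lemma 2.6]{tv} gives $|A_1-A_1|\le K^2|A|$, and then
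\[
|A_1+A_2|\le\frac{|A_1-A_0||A_0+A_2|}{|A_0|}\le K^4|A|.
\]
Put $X=A_1\cup A_2$. The identity $(c^{-1}a)(bb_0^{-1})=db_0^{-1}$ shows that $xy\in X$ for at least $|A|^2/K$ pairs $(x,y)\in X\times X$. Hence $X$ is weakly $O(K^4)$-closed. Since $c^{-1}A\subseteq X$ and $|X|\le2|A|$, the corollary follows from Theorems \ref{thm:main} and \ref{thm:char}.
\end{proof}

\end{document}
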